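\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{notarem}[thm]{Notation--Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\pp}{\mathbf P}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}
\newcommand{\tX}{\tilde X}
\newcommand{\tY}{\tilde Y}
\newcommand{\tpi}{\tilde\pi}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\proof}{\noindent{\bf Proof:}\ }
\newcommand{\qed}{$\quad\diamond$\par\medskip}

\title{The degree of irrationality of Dolgachev surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The degree of irrationality $\irr(S)$ of a surface $S$ is the least degree of a dominant rational map $S\dashrightarrow\pp^2$. In this paper we study it for the {\em Dolgachev surfaces of type $(m,n)$}. These are the relatively minimal elliptic surfaces $S\to\pp^1$ with $p_g=q=0$ and exactly two multiple fibres, of coprime multiplicities $2\le m<n$.

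Such a surface is simply connected and homeomorphic to the plane blown up at nine points (\cite{do}, \cite{fm}), and its Chow group of $0$-cycles is $\Z$ (\cite{bkl}). We show that the degree of irrationality is nevertheless unbounded on this class, and we compute it whenever $n$ is large with respect to $m$.

Lower bounds for the degree of irrationality usually come from traces of holomorphic forms (see \cite{bdelu} and the survey \cite{cm}), and so they give nothing when $p_g=q=0$. Chen and Stapleton, \cite{cs}, use forms in positive characteristic to obtain Fano hypersurfaces with arbitrarily large degree of irrationality, but the dimension of their examples tends to infinity.

Dolgachev surfaces have been considered recently by Lee and Zhang, \cite{lz}. They prove that $\irr(S)\ge3$ if $S$ is very general, and they construct special surfaces with $\irr(S)=2$ and $\irr(S)=3$. To our knowledge no better lower bound was available, and it was not known whether the degree of irrationality of surfaces with $p_g=q=0$ is bounded.

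The Jacobian $J$ of the generic fibre of $S$ acts on that fibre by translations. We denote by $c(S)$ the least order of a finite subgroup $\Lambda\subset J$, defined over $\C(\pp^1)$, such that the fibre of multiplicity $m$ is no longer multiple on the relatively minimal model of $S/\Lambda$. Our main result is:

\begin{thm}\label{Main}
a) Let $S$ be a Dolgachev surface of type $(m,n)$. Then $m\le c(S)\le m^2$ and $\irr(S)\le c(S)$. Moreover either $\irr(S)=c(S)$ or $\irr(S)>\frac1{12}(mn)^{1/3}$. In particular
$$\tfrac1{12}\,m^{2/3}<\irr(S)\le m^2 .$$

b) If $n\ge1728\,m^5$, then $\irr(S)=c(S)$. If in addition the Jacobian surface of $S$ has twelve nodal fibres, as is the case for general $S$, then
$$\irr(S)=m^2 .$$

c) For all coprime $m\ge2$ and $n\ge1728\,m^2$ there is a Dolgachev surface of type $(m,n)$ with $\irr(S)=m$. Hence every positive integer is the degree of irrationality of a surface homeomorphic to the plane blown up at nine points.
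\end{thm}

So the degree of irrationality is bounded on a set of Dolgachev surfaces if and only if the smaller multiplicity is bounded. We have not tried to optimize the constants, and when $n$ is close to $m$ we only have the estimates of a).

The upper bound is elementary, and quotients by translations are used in the same way in the examples of \cite{lz}. The main point is to prove that a map of low degree must be compatible with the elliptic pencil. For this we estimate in two ways the self-intersection of the ramification curves on the Galois closure. The use of the index theorem on such curves is familiar from Kulikov's work on generic covers of the plane, \cite{ku}, where the self-intersections are computed by counting cusps. Here both the singularities and the monodromy group are arbitrary, and that count is replaced by a vanishing argument on the self-product of the surface.

The plan of the paper is the following.

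In section 2 we bound from below the self-intersection of the ramification curves of a finite cover of normal surfaces.

In section 3 we deduce that, on an elliptic surface with highly divisible canonical class, an indecomposable map of low degree preserves the pencil.

In section 4 we apply this to surfaces with $p_g=q=0$ and prove part a) of the theorem. In section 5 we compute $c(S)$ in two cases and obtain parts b) and c).

\medskip
{\em Notation and conventions:} We work over $\C$, and surfaces are irreducible and projective. Numerical equivalence is written $\sim$. On a normal surface we use Mumford's $\Q$-valued intersection product of Weil divisors (see \cite{sa}). It satisfies the index theorem and the projection formula for finite maps, and it is non-negative on two effective divisors without common components. Push--forwards of nef divisors are nef.

A dominant rational map of surfaces is {\em primitive} if it has degree $\ge2$ and the extension of function fields has no proper intermediate field. Given an elliptic surface $\alpha:S\to\pp^1$, we write $F$ for a general fibre. A curve on a blow-up of $S$ is {\em vertical} if it lies over a point of $\pp^1$, and {\em horizontal} otherwise. A dominant map $\psi:S\dashrightarrow Y$ to a surface {\em preserves the pencil} if some smooth model of $Y$ has a morphism $\gamma$ to $\pp^1$ with connected fibres such that $\gamma\circ\psi=u\circ\alpha$ for a finite map $u:\pp^1\to\pp^1$.

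\section{The ramification of a finite cover}\label{covers}

No elliptic pencil appears in this section. We work in the following situation:

\begin{assu}\label{setup}
$\tpi:\tX\to\tY$ is a generically finite morphism of degree $d\ge2$ between smooth surfaces, and $\tY\to Y$ is a birational morphism onto a normal surface. $H$ is an integral divisor on $\tY$, numerically equivalent to the pull--back of an ample $\Q$-Cartier $\Q$-divisor of $Y$. One has $HC>0$ for every $(-1)$-curve $C$ of $\tY$.
\end{assu}

\begin{notarem}\label{nota}\rm
We set $G=\tpi^*H$ and $N=H^2>0$. Let $\tX\to X\stackrel{\pi}{\to}Y$ be the Stein factorization of $\tX\to Y$. The curves contracted by $\tY\to Y$, resp.\ by $\tX\to X$, are those orthogonal to $H$, resp.\ to $G$; we call them {\em exceptional}. We keep the letters $H$ and $G$ for the push--forwards to $Y$ and $X$, and we denote by $R=K_X-\pi^*K_Y\ge0$ the ramification divisor of $\pi$.

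Let $Z$ be the normalization of $Y$ in the Galois closure of $\C(X)/\C(Y)$, let $\Gamma$ be the Galois group, and let $p_1,\dots,p_d:Z\to X$ be the $d$ morphisms over $Y$. For divisors on $Z$ we put $\langle D,D'\rangle=DD'/|\Gamma|$. Thus $\langle p_i^*D,p_i^*D'\rangle=DD'/d$ for divisors $D,D'$ on $X$.

Removing from $Y$ the finitely many images of the exceptional curves of $\tY$ and $\tX$, we get an open set $Y^0$, with preimages $X^0\subset X$ and $Z^0\subset Z$. We regard $Y^0$ and $X^0$ also as open subsets of $\tY$ and $\tX$. For $i\ne j$ we denote by $R_{ij}=R_{ji}$ the effective divisor on $Z$ whose restriction to $Z^0$ is the divisorial part of the scheme-theoretic preimage of the diagonal under $(p_i,p_j):Z^0\to X^0\times X^0$.
\end{notarem}

Our goal is the following inequality:

\begin{thm}\label{ram}
Under assumption \ref{setup} one has
$$\sum_{i\ne j}\langle R_{ij},R_{ij}\rangle\ \ge\ -2\,(K_X^2-dK_Y^2+5RG),$$
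where the sum is over ordered pairs.
\end{thm}

The proof rests on three lemmas.

\begin{lem}\label{sum}
For every $i$ one has $\sum_{j\ne i}R_{ij}=p_i^*R$.
\end{lem}
\proof Near a general point of a prime divisor of $Z$, the map $Z\to Y$ has the form $(u,w)\mapsto(u,w^r)$ in analytic coordinates. Over a neighbourhood of the image point, $X$ is a disjoint union of bidiscs, each mapping by $(u,x)\mapsto(u,x^s)$ for some $s$ dividing $r$. Exactly $s$ of the maps $p_i$ take values in a given bidisc, namely those with $x=\zeta w^{r/s}$, $\zeta^s=1$. So the prime divisor has coefficient $r/s$ in $R_{ij}$ if $p_i$ and $p_j$ take values in the same bidisc, and $0$ otherwise. Its coefficient in $p_i^*R$ is $(s-1)r/s$.\qed

\begin{lem}\label{adjoint}
Under assumption \ref{setup}:

i) $K_{\tY}+3H$ is nef, and hence so is $K_Y+3H$;

ii) outside the exceptional curves, $|K_{\tY}+4H|$ has no base points and separates tangent vectors;

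iii) outside the exceptional curves, $|K_{\tX}+2G|$ has no base points.
\end{lem}
\proof By the cone theorem, it is enough to check i) on the $K_{\tY}$-negative extremal rays. Such a ray is spanned by a curve $C$ with $K_{\tY}C\ge-3$ which is either a $(-1)$-curve or has $C^2\ge0$. One has $HC\ge1$, by assumption in the first case and by the index theorem in the second.

For ii) and iii) we use Reider's theorem, \cite{re}. Let $L$ be a nef divisor on a smooth surface. If $L^2\ge5$, every base point of $|K+L|$ lies on an effective divisor $E$ with $LE\le1$. If $L^2\ge10$, every point where $|K+L|$ fails to separate tangent vectors lies on an effective divisor $E$ with $LE\le2$. Now $(4H)^2\ge16$ and $(2G)^2=4dN\ge8$. By divisibility $LE=0$ in all the cases at hand, so $E$ is made of exceptional curves.\qed

We set $A=\tpi^*(K_{\tY}+4H)$, which is nef, and $\tilde M=K_{\tX}+A+G$. The push--forward of $\tilde M$ to $X$ is
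$$M=K_X+\pi^*K_Y+5G .$$
We write $V=\tX\times\tX$, and $\Delta\subset V$ for the diagonal. For a divisor $D$ on $\tX$, we denote by $D\boxplus D$ the sum of its two pull--backs to $V$.

\begin{lem}\label{pole}
There are an effective divisor $W\subset V$, containing $\Delta$ and all pairs $(x,x')$ with $\tpi(x)=\tpi(x')$, and a homomorphism
$$\theta:\II\to\MM:=\OO_W(\tilde M\boxplus\tilde M),$$
where $\II\subset\OO_W$ is the ideal of $\Delta$, with the following property. If $x$ is a general point of any component of $R$, then near $(x,x)$ the divisor $W$ is smooth and $\theta$ is an isomorphism.
\end{lem}
\proof On each component of $R$ fix a point $x_k\in X^0$ where $d\pi\ne0$. The required property is open, so it suffices to obtain it at the points $x_k$. Let $s_0,s_1\in H^0(\tX,A)$ be the pull--backs of two general sections of $K_{\tY}+4H$. By lemma \ref{adjoint}, ii), the function $s_1/s_0$ is not constant, and at each $x_k$ it is regular with non-zero differential. We define $W\in|A\boxplus A|$ by the equation
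$$s_0(x)s_1(x')-s_1(x)s_0(x')=0 .$$
Then $W$ contains the required pairs and is smooth at the points $(x_k,x_k)$.

The scheme $W$ is Gorenstein of dimension $3$, and $\MM=\omega_W(G\boxplus G)$ by adjunction. So there is an exact sequence
$$0\to\omega_V(G\boxplus G)\to\omega_V(W+G\boxplus G)\to\MM\to0 .$$
The divisors $G\boxplus G$ and $W+G\boxplus G$ are nef and big, and Kawamata--Viehweg vanishing gives $H^1(W,\MM)=0$.

Since $\Delta$ is smooth of codimension $1$ in $W$, duality for the embedding $\Delta\subset W$ gives ${\cal H}om(\OO_\Delta,\omega_W)=0$ and ${\cal E}xt^1_W(\OO_\Delta,\omega_W)=\omega_\Delta$. Applying ${\cal H}om(-,\MM)$ to $0\to\II\to\OO_W\to\OO_\Delta\to0$, we therefore get
$$0\to\MM\to{\cal H}om(\II,\MM)\to\OO_\Delta(K_{\tX}+2G)\to0 .$$
By lemma \ref{adjoint}, iii), there is a section $\sigma$ of $K_{\tX}+2G$ vanishing at none of the $x_k$. It lifts to a homomorphism $\theta:\II\to\MM$, because $H^1(W,\MM)=0$. Near $(x_k,x_k)$ the ideal $\II$ is generated by one function $h$, and the last sequence reads $0\to\MM\to h^{-1}\MM\to h^{-1}\MM/\MM\to0$. So $\sigma(x_k)\ne0$ means that $\theta(h)$ generates $\MM$ at $(x_k,x_k)$.\qed

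\noindent{\bf Proof of Theorem \ref{ram}:} Fix $i\ne j$ with $R_{ij}\ne0$. Since $Z^0$ is reduced and $\pi p_i=\pi p_j$, the map $(p_i,p_j)$ sends $Z^0$ to $W$, and its image is not contained in $\Delta$. The section $\theta(1)$ of $\MM$ is regular on $W\setminus\Delta$. It pulls back to a rational section $\tau$ of $p_i^*M+p_j^*M$ on $Z^0$, with no poles along curves outside $R_{ij}$.

Let $D$ be a component of $R_{ij}$. By lemma \ref{sum}, $p_i(D)$ is a component of $R$. So by lemma \ref{pole}, at the general point of $D$ the section $\tau$ is the pull--back of a generator of $\MM$ divided by a generator of $\II$. Its order of pole along $D$ is thus exactly the coefficient of $D$ in $R_{ij}$. Hence
$$\operatorname{div}\tau=T-R_{ij},$$
where $T$ is effective and has no component in common with $R_{ij}$. From $\langle R_{ij},T\rangle\ge0$ we get
$$\langle R_{ij},R_{ij}\rangle\ge-\langle R_{ij},p_i^*M+p_j^*M\rangle ,$$
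which holds trivially also when $R_{ij}=0$. By lemma \ref{sum}, the right hand sides add up to $-2\sum_i\langle p_i^*R,p_i^*M\rangle=-2RM$. Finally $RM=K_X^2-dK_Y^2+5RG$.\qed

\section{Elliptic surfaces with a primitive map of low degree}\label{primitive}

This section is devoted to the following result, in which the target surface is arbitrary:

\begin{thm}\label{pencil}
Let $\alpha:S\to\pp^1$ be a relatively minimal elliptic surface. Let $f$ be an integral divisor such that $F\sim\nu f$ with $\nu>0$, and write $K_S\sim\kappa f$. If $\psi$ is a primitive map of degree $d$ from $S$ to a surface and $\kappa\ge288\,d^3$, then $\psi$ preserves the pencil.
\end{thm}

We argue by contradiction, and so until the end of the section we suppose:

\begin{assu}\label{bad}
$S$, $f$, $\kappa$ are as in theorem \ref{pencil}, and $\psi$ is a primitive map of degree $d$ that does not preserve the pencil.
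\end{assu}

We use the letters $f$, $F$ also for the pull--backs to blow-ups of $S$.

\begin{lem}\label{model}
The map $\psi$ is represented by a morphism $\tpi:\tX\to\tY$, with $\tX$ a blow-up of $S$, such that assumption \ref{setup} holds for $H=\tpi_*f$ and all the exceptional curves of $\tX$ are vertical.
\end{lem}
\proof Start with any smooth model of the target. Finitely many curves of $S$ are contracted by $\psi$. The valuation of each of them restricts to a divisorial valuation of the target, so after finitely many blow-ups we reach a smooth model $\tY$ such that $S\dashrightarrow\tY$ contracts no curve. Resolving the indeterminacy only adds vertical curves. We obtain a morphism $\tpi:\tX\to\tY$ that contracts no horizontal curve.

Every fibre of $\tpi$ then has finite image in $\pp^1$. So a given point of $\tY$ does not lie on $\tpi(F)$ for general $F$, and $|\tpi_*F|$ is base point free. For the same reason a given irreducible curve $C\subset\tX$ is not a component of the effective divisor $\tpi^*\tpi_*F-F$ for general $F$. Setting $H=\tpi_*f$ and $G=\tpi^*H$, we get
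\begin{equation}\label{Gf}
GC\ge fC\ge0 .
\end{equation}
If $H^2=0$, then $|\tpi_*F|$ maps $\tY$ onto a curve and contracts $\tpi(F)$, and the Stein factorization shows that $\psi$ preserves the pencil. So $H^2>0$.

By (\ref{Gf}), the curves with $GC=0$ are vertical. If we blow down a $(-1)$-curve of $\tY$ orthogonal to $H$, then $G$ does not change, and so the new morphism still contracts no horizontal curve. We may therefore assume that there is no such $(-1)$-curve. We take for $\tY\to Y$ the birational morphism in the Stein factorization of the map given by $|\tpi_*F|$.\qed

From now on we use notation \ref{nota}, and we write $f$ also for the push--forward to $X$. On $\tX$ the divisors $f$ and $G$ are orthogonal to the exceptional curves, so intersection numbers with them can be computed on either $\tX$ or $X$. In particular $f$ is nef on $X$, with $f^2=K_Xf=0$ and $fG=N$. We set
$$b=RG,\qquad e=Rf .$$

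\begin{lem}\label{numbers}
One has $0\le e\le3N$, $b\ge\kappa N$ and
$$-\sum_{i\ne j}\langle R_{ij},R_{ij}\rangle\le10\,b+18\,dN .$$
\end{lem}
\proof Since $K_Xf=0$, we have $e=-K_YH$, and $e\ge0$ because $f$ is nef. By lemma \ref{adjoint}, i), the numbers
$$(K_Y+3H)H=3N-e,\qquad (K_Y+3H)^2=K_Y^2-6e+9N$$
are non-negative. So $e\le3N$ and $-K_Y^2\le9N$.

The class $K_{\tX}-\kappa f$ is represented by an effective divisor, hence $b=K_XG+de\ge\kappa N$. Finally $K_X$ is orthogonal to the non-zero isotropic class $f$, so $K_X^2\le0$ by the index theorem. The last inequality now follows from theorem \ref{ram}.\qed

We turn to the estimate in the opposite direction. Denote again by $H$ its pull--back to $Z$, so that $\langle H,H\rangle=N$. By the index theorem, the real numerical classes on $Z$ orthogonal to $H$ form a Euclidean space with norm $|v|^2=-\langle v,v\rangle$.

The nef classes $f_i=p_i^*f$ satisfy $\langle f_i,f_i\rangle=0$, $\langle f_i,H\rangle=N/d$ and $\sum f_i=H$. So we can write
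\begin{equation}\label{vi}
f_i=\frac1d\,(H+\sqrt N\,v_i),\qquad v_i\in H^\perp,\quad|v_i|=1,\quad\sum v_i=0 .
\end{equation}
We put $\mu_{ij}=\frac14|v_i-v_j|^2\in[0,1]$. The next lemma is the only place where primitivity is used.

\begin{lem}\label{spread}
One has $\mu_{ij}>0$ for $i\ne j$, and $\sum_{i\ne j}\mu_{ij}^{-1}<12\,d^3$.
\end{lem}
\proof The group $\Gamma$ acts on $H^\perp$ by isometries and permutes the $v_i$ according to its action on the indices, which is transitive and primitive. Let $r_1\le\dots\le r_{d-1}$ be the distances from $v_i$ to the other $v_j$. They do not depend on $i$.

Fix $k$, and join two distinct indices $i$, $j$ by an edge when $|v_i-v_j|\le r_k$. Every vertex of this graph has at least $k$ neighbours. The connected components form a $\Gamma$-invariant partition, so the graph is connected. Along a shortest path with $L$ edges, the vertices in positions $0,3,6,\dots$ have pairwise disjoint closed neighbourhoods. Hence $(\lfloor L/3\rfloor+1)(k+1)\le d$, and $L<3d/(k+1)$.

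Since the unit vectors $v_i$ add up to zero, two of them form an obtuse angle and are at distance $>\sqrt2$. The triangle inequality gives $r_k>\sqrt2\,(k+1)/(3d)$. Therefore
$$\sum_{i\ne j}\mu_{ij}^{-1}=4d\sum_{k=1}^{d-1}r_k^{-2}<18\,d^3\sum_{k\ge1}\frac1{(k+1)^2}<12\,d^3 .\quad\diamond$$

\begin{lem}\label{index}
Let $x_{ij}=\langle R_{ij},H\rangle$ and $y_{ij}=\langle R_{ij},f_i+f_j\rangle$. Then
$$\mu_{ij}\,x_{ij}^2\le-N\langle R_{ij},R_{ij}\rangle+2d\,x_{ij}y_{ij}.$$
\end{lem}
\proof We drop the indices from $x$, $y$, $\mu$, and note that $x,y\ge0$. Write $R_{ij}\sim\frac xNH+\rho$ with $\rho\in H^\perp$. The vector $w=\frac12(v_i+v_j)$ has $|w|^2=1-\mu$, and (\ref{vi}) gives $\sqrt N\langle\rho,w\rangle=\frac d2y-x$. By the Cauchy--Schwarz inequality, $(x-\frac d2y)^2\le N|\rho|^2(1-\mu)$. Multiplying by $1+\mu$, we get
$$N|\rho|^2\ge(1+\mu)\left(x-\tfrac d2y\right)^2\ge(1+\mu)x^2-2d\,xy .$$
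This is the claim, since $-N\langle R_{ij},R_{ij}\rangle=N|\rho|^2-x^2$.\qed

\noindent{\bf Proof of Theorem \ref{pencil}:} By lemma \ref{sum}, $\sum_{j\ne i}x_{ij}=b/d$ for every $i$, and $\sum_{i\ne j}y_{ij}=2e$. In particular $x_{ij}\le b/d$, and
$$2d\sum_{i\ne j}x_{ij}y_{ij}\le4be\le12\,bN .$$
If $\kappa\ge288\,d^3$, then $b\ge288\,d^3N$ by lemma \ref{numbers}, and so $18\,dN\le2b$. Lemmas \ref{index} and \ref{numbers} now give
$$\sum_{i\ne j}\mu_{ij}x_{ij}^2\le N(10\,b+18\,dN)+12\,bN\le24\,bN .$$
By the Cauchy--Schwarz inequality and lemma \ref{spread},
$$b^2=\Big(\sum_{i\ne j}x_{ij}\Big)^2\le\sum_{i\ne j}\mu_{ij}^{-1}\cdot\sum_{i\ne j}\mu_{ij}x_{ij}^2<288\,d^3\,bN .$$
This contradicts $b\ge288\,d^3N$.\qed

\section{Elliptic surfaces with $p_g=q=0$}\label{pgzero}

Here we pass from primitive maps to arbitrary maps to the plane, and then we specialize to Dolgachev surfaces. For a relatively minimal elliptic surface $S$, we denote by $\nu(S)$ the least common multiple of the multiplicities of the fibres. We are going to show:

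\begin{thm}\label{factor}
Let $S\to\pp^1$ be a relatively minimal elliptic surface with $p_g=q=0$, and let $\psi:S\dashrightarrow\pp^2$ be dominant of degree $d$. If $\nu(S)\ge(12d)^3$, then $\psi$ factors through a map $S\dashrightarrow T$ onto a rational elliptic surface, which sends fibres to fibres.
\end{thm}

We first recall the standard facts that we need (see \cite{do} and \cite{cd}, Ch.~V). Let $\KK=\C(\pp^1)$, with completion $\KK_t$ at $t\in\pp^1$. The generic fibre $S_\eta$ of a relatively minimal elliptic surface $S\to\pp^1$ is a torsor under its Jacobian $J$. So it defines a class $\xi\in H^1(\KK,J)$, with local components $\xi_t\in H^1(\KK_t,J)$.

\begin{itemize}
\item[(E1)] The multiplicity of the fibre over $t$ is the order of $\xi_t$. If $J$ has good reduction at $t$, then $H^1(\KK_t,J)\simeq(\Q/\Z)^2$.
\item[(E2)] One has $p_g(S)=q(S)=0$ iff the Jacobian surface is rational. In this case $K_S\sim\delta F$ with $\delta=-1+\sum(1-1/m_i)$, where the $m_i$ are the multiplicities, and $S$ is rational iff it has at most one multiple fibre.
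\item[(E3)] (Ogg--Shafarevich) If the Jacobian surface is rational, then the map $H^1(\KK,J)\to\bigoplus_tH^1(\KK_t,J)$ is an isomorphism.
\end{itemize}

The numerical class of $F$ is divisible by every $m_i$, hence by $\nu(S)$. If $p_g=q=0$, then $\xi$ has order $\nu(S)$ by (E1) and (E3). Since the Brauer group of $\KK$ vanishes, it follows that $S_\eta$ carries a divisor of degree $\nu(S)$.

\begin{notarem}\label{fibred}\rm
Let $S$ have $p_g=q=0$ and let $\chi:S\dashrightarrow T$ preserve the pencil. Then also $p_g(T)=q(T)=0$. The fibres of $T\to\pp^1$ have genus $0$ or $1$, and we take $T$ relatively minimal. In genus $0$ we set $\nu(T)=1$; the generic fibre then has a divisor of degree $\nu(T)$ in both cases.

We write $\deg\chi=a_0a_1$, where $a_0$ is the degree of the map $u$ between the bases and $a_1$ is the degree of $\chi$ on $F$. Pulling back a divisor of degree $\nu(T)$, we get a divisor $D$ on $S$ with $DF=a_1\nu(T)$. This number is divisible by $\nu(S)$, so
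\begin{equation}\label{indices}
\nu(S)\le a_1\,\nu(T).
\end{equation}
\end{notarem}

\noindent{\bf Proof of Theorem \ref{factor}:} Consider the fields between $\C(\pp^2)$ and $\C(S)$ such that the corresponding map from $S$ preserves the pencil; $\C(S)$ is one of them. Choose a minimal one, $\C(T)$, with $T$ as in \ref{fibred}. Write $d=d_1d_2$, where $d_1$ is the degree of $S\dashrightarrow T$. By (\ref{indices}),
$$\nu(T)\ge1728\,d^3/d_1\ge1728\,d_2^3 .$$
In particular the fibres of $T$ have genus $1$.

Suppose that $T$ is not rational. By (E2) it has at least two multiple fibres, and the list of multiplicities is not $(2,2)$, since $\nu(T)>2$. So $\delta\ge1/6$ for $T$. The fibre of $T$ is numerically $\nu(T)f$ for an integral divisor $f$, and $K_T\sim\kappa f$ with $\kappa=\delta\,\nu(T)\ge288\,d_2^3$.

As $\C(T)\ne\C(\pp^2)$, we can choose a maximal proper subfield of $\C(T)$ containing $\C(\pp^2)$. It defines a primitive map from $T$ of degree $\le d_2$, which preserves the pencil of $T$ by theorem \ref{pencil}. Its composition with $S\dashrightarrow T$ preserves the pencil of $S$, against the minimality of $\C(T)$.\qed

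Now let $S$ be a Dolgachev surface of type $(m,n)$, and let $t_1$, $t_2$ be the points below the fibres of multiplicity $m$, $n$. If $\lambda:J\to J'$ is an isogeny over $\KK$ with kernel $\Lambda$, then $S_\eta/\Lambda$ is the torsor under $J'$ of class $\lambda_*\xi$. So by (E1)
$$c(S)=\min\{\deg\lambda\ :\ \lambda\mbox{ a $\KK$-isogeny from $J$ with }\lambda_*\xi_{t_1}=0\}.$$

\begin{lem}\label{upper}
If $S$ is a Dolgachev surface of type $(m,n)$, then $m\le c(S)\le m^2$ and $\irr(S)\le c(S)$.
\end{lem}
\proof Multiplication by $m$ has degree $m^2$ and kills $\xi_{t_1}$. Conversely, if $\lambda_*\xi_{t_1}=0$, then applying the dual isogeny we see that $m$ divides $\deg\lambda$.

For such a $\lambda$, the relatively minimal model of $S_\eta/\Lambda$ is dominated by $S$ with degree $\deg\lambda$, so it has $p_g=q=0$. Only its fibre over $t_2$ can be multiple, and therefore it is rational by (E2).\qed

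\begin{lem}\label{lower}
Let $S$ be a Dolgachev surface of type $(m,n)$. If there is a dominant map $S\dashrightarrow\pp^2$ of degree $d$ with $mn\ge(12d)^3$, then $d\ge c(S)$.
\end{lem}
\proof Here $\nu(S)=mn$. Let $S\dashrightarrow T$ be the map given by theorem \ref{factor}, and let $u$, $a_0$, $a_1$ be as in \ref{fibred}, so that $a_0a_1\le d$. Let $T_\KK$ be the base change via $u$ of the generic fibre of $T$. The morphism $S_\eta\to T_\KK$ of curves of genus $1$ induces a $\KK$-isogeny $\lambda$ of degree $a_1$ between the Jacobians, and $T_\KK$ has class $\lambda_*\xi$. Hence $\lambda_*\xi_{t_1}$ is the restriction of the local class $\zeta$ of $T$ at $u(t_1)$ to the field $\KK_{t_1}$, an extension of some degree $r\le a_0$.

Suppose that $\zeta\ne0$. Since $T$ is rational, it has no other multiple fibre, and so $\zeta$ has order $\nu(T)$. The restriction of $\zeta$ is killed by $m$, and taking corestriction we get $mr\zeta=0$. Then (\ref{indices}) gives
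$$mn\le a_1\nu(T)\le a_1a_0\,m\le dm .$$
So $n\le d$, which is impossible because $n^2>mn\ge(12d)^3$.

Thus $\zeta=0$. It follows that $\lambda_*\xi_{t_1}=0$ and $d\ge a_1\ge c(S)$.\qed

\noindent{\bf Proof of Theorem \ref{Main}, a):} The first assertions are lemma \ref{upper}. If $\irr(S)\le\frac1{12}(mn)^{1/3}$, then $\irr(S)=c(S)$ by lemmas \ref{upper} and \ref{lower}. The last inequalities follow, since $c(S)\ge m$ and $n>m$.\qed

\section{The examples}\label{examples}

By (E1)--(E3), given a rational elliptic surface with a section, two smooth fibres of it and coprime integers $2\le m<n$, there is a Dolgachev surface of type $(m,n)$ with that Jacobian and with multiple fibres at the chosen points. We show that both extreme values of $c(S)$ occur for every type.

\begin{prop}\label{general}
If the Jacobian surface of a Dolgachev surface $S$ of type $(m,n)$ has twelve nodal fibres, then $c(S)=m^2$.
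\end{prop}
\proof We claim that $J$ has no subgroup $\Lambda$ of prime order $\ell$ defined over $\KK$. At each of the twelve points $t$ of bad reduction, $J$ is a Tate curve whose parameter $z$ is a uniformizer of $\KK_t$. The only Galois-stable subgroup of order $\ell$ of this curve is the group of $\ell$-th roots of unity, and the quotient by it is the Tate curve with parameter $z^\ell$. So the relatively minimal model of $J/\Lambda$ would have twelve fibres of type $I_\ell$, and Euler number at least $24$. But it is dominated by a rational surface, so it is rational and has Euler number $12$. This proves the claim.

Every $\KK$-isogeny from $J$ is multiplication by an integer $k$ followed by a $\KK$-isogeny with cyclic kernel. By the claim the latter is an isomorphism. If the isogeny kills $\xi_{t_1}$, then $m$ divides $k$, and its degree is $k^2\ge m^2$.\qed

\begin{prop}\label{special}
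For all coprime $2\le m<n$ there is a Dolgachev surface of type $(m,n)$ with $c(S)=m$.
\end{prop}
\proof Take as Jacobian the rational elliptic surface
$$y^2=x^3+t^2x+t^3,$$
whose singular fibres are two fibres of type $I_0^*$, over $0$ and $\infty$. Choose distinct points $t_1,t_2\ne0,\infty$. The curve $J$ is the quadratic twist by $\sqrt t$ of a constant curve. So the Galois group of $\KK$ acts on its torsion points by $\pm1$, and every finite subgroup of $J$ is defined over $\KK$.

The Galois group $\hat\Z$ of $\KK_{t_1}$ acts trivially on the torsion points. By the Kummer sequence, $\xi_{t_1}$ comes from an element of
$$H^1(\KK_{t_1},J[m])=\operatorname{Hom}(\hat\Z,J[m]).$$
The image of this homomorphism is a cyclic group $\Lambda$ of order at most $m$, and the isogeny $J\to J/\Lambda$ kills $\xi_{t_1}$. So $c(S)\le m$, and equality holds by lemma \ref{upper}.\qed

\noindent{\bf Proof of Theorem \ref{Main}, b) and c):} If $n\ge1728\,m^5$, then $\irr(S)\le m^2\le\frac1{12}(mn)^{1/3}$, and a) gives $\irr(S)=c(S)$. Together with proposition \ref{general}, this proves b).

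If $n\ge1728\,m^2$ and $S$ is the surface of proposition \ref{special}, then $\irr(S)\le m\le\frac1{12}(mn)^{1/3}$, and a) gives $\irr(S)=m$. For any $m\ge2$ one can take $n=1728\,m^2+1$. The value $1$ is attained by the plane blown up at nine points itself.\qed

\begin{thebibliography}{99}

\bibitem{bdelu} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld, B.~Ullery, {\em Measures of irrationality for hypersurfaces of large degree}, Compos. Math. {\bf 153} (2017), 2368--2393.

\bibitem{bkl} S.~Bloch, A.~Kas, D.~Lieberman, {\em Zero cycles on surfaces with $p_g=0$}, Compos. Math. {\bf 33} (1976), 135--145.

\bibitem{cm} N.~Chen, O.~Martin, {\em A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem{cs} N.~Chen, D.~Stapleton, {\em Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma {\bf 8} (2020), e24.

\bibitem{cd} F.~Cossec, I.~Dolgachev, {\em Enriques surfaces I}, Progress in Mathematics {\bf 76}, Birkh\"auser (1989).

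\bibitem{do} I.~Dolgachev, {\em Algebraic surfaces with $q=p_g=0$}, in: Algebraic surfaces (C.I.M.E. 1977), Liguori, Napoli.

\bibitem{fm} R.~Friedman, J.~W.~Morgan, {\em On the diffeomorphism types of certain algebraic surfaces I}, J. Differential Geom. {\bf 27} (1988), 297--369.

\bibitem{ku} Vik.~S.~Kulikov, {\em On Chisini's conjecture}, Izv. Math. {\bf 63} (1999), 1139--1170.

\bibitem{lz} Y.~Lee, D.-Q.~Zhang, {\em Degree of irrationality of properly elliptic surfaces}, arXiv:2608.27895.

\bibitem{re} I.~Reider, {\em Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. {\bf 127} (1988), 309--316.

\bibitem{sa} F.~Sakai, {\em Weil divisors on normal surfaces}, Duke Math. J. {\bf 51} (1984), 877--887.

\end{thebibliography}
\end{document}
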